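\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qpc}{\Q_p^c}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathcal O}
\newcommand{\Opt}{\oo_p^t}
\newcommand{\ff}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\sF}{\mathsf F}
\newcommand{\sV}{\mathsf V}
\newcommand{\rr}{\mathbf r}
\newcommand{\Gm}{\hat{\mathbb G}_m}
\newcommand{\Ga}{\hat{\mathbb G}_a}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
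\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Log}{Log}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}

\title{Equivariant epsilon constants and formal groups\\ in weakly ramified extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N/K$ be a weakly ramified Galois extension of $p$-adic fields and let $\ff$ be a commutative formal group over $\oo_K$, of any dimension and any height. We express the equivariant Euler characteristic of $\ff(\p_N)$ in terms of Galois Gau\ss\ sums and an Euler factor of $\ff$. For the multiplicative group the formula is Breuning's local epsilon constant conjecture, so it contains the theorem of Bley and Cobbe. For every formal group that is not toric, for instance that of a supersingular elliptic curve, we show that the Euler characteristic exists only for weakly ramified extensions.
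\end{abstract}

\section{Introduction}

Let $N/K$ be a finite Galois extension of $p$-adic fields with group $G$. Breuning \cite{Br} attached to it an element
\[
R_{N/K}=T_{N/K}+C_{N/K}+U_{N/K}-M_{N/K}
\]
of the relative algebraic $K$-group $K_0(\Zp[G],\Qp)$. This element compares the Galois Gau\ss\ sums of $N/K$ with the Galois structure of $N^\times$.

\begin{conjecture}[{\cite[Conj.~3.2]{Br}}]\label{conj}
The element $R_{N/K}$ vanishes.
\end{conjecture}

This would imply the global epsilon constant conjecture of \cite{BB} and Chinburg's $\Omega(2)$-conjecture \cite{Ch}. Breuning proved it for tame extensions and, if $p$ is odd, for abelian extensions of $\Qp$. Extensions of small degree are treated in \cite{BD}. The extension $N/K$ is called weakly ramified if the lower ramification group $G_2$ is trivial. Bley and Cobbe \cite[Th.~1]{BC1} proved Conjecture~\ref{conj} for weakly ramified extensions under five further assumptions: $p$ is odd, $K/\Qp$ is unramified, $G$ is abelian, the inertia group is cyclic, and the inertia degree is prime to $[K:\Qp]$.

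Call a formal group \emph{toric} if it is an unramified twist of a power of $\Gm$. Analogues of Conjecture~\ref{conj} for toric groups are studied in \cite{IV} for tame extensions, and in \cite{BC2,BC3} for the extensions of \cite{BC1}. They are cases of the local $\varepsilon$-conjecture of \cite{FK}, because the points of a toric group account for essentially all of the Galois cohomology of its Tate module. For other formal groups this is no longer so. If $\ff$ is the formal group of a supersingular elliptic curve, then $\ff(\p_N)$ is only one half of $H^1(N,T_p\ff)$, and the $\varepsilon$-conjecture involves it only together with its dual.

In this paper we determine the class of $\ff(\p_N)$ itself, for every formal group $\ff$. In Section~\ref{sec:def} we define a complex $\CC(N,\ff)$, which is just $\ff(\p_N)$ if $\ff$ has no toric part and which represents the fundamental class if $\ff=\Gm$. Its Euler characteristic, taken with respect to the logarithm of $\ff$, gives a cohomological term $C_{N/K}(\ff)$. Let $d=\dim\ff$, let $q$ be the order of the residue field of $K$, let $I$ be the inertia group and $\sigma$ a Frobenius element. Put $L_\ff(T)=\prod_\alpha(1-q\alpha^{-1}T)$, where $\alpha$ runs through the Frobenius eigenvalues of the finite height part of the special fibre of $\ff$. The correction term $M_{N/K}(\ff)$ is represented by
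\[
q^{-d}\sigma^{2d}L_\ff(\sigma)^{-1}e_I+1-e_I .
\]
(If $L_\ff(\sigma)e_I$ has a vanishing component, both terms are regularized; see Section~\ref{sec:R}.) We set
\[
R_{N/K}(\ff)=d\,T_{N/K}+C_{N/K}(\ff)+d\,U_{N/K}-M_{N/K}(\ff).
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $p$ be any prime, let $N/K$ be any weakly ramified Galois extension of $p$-adic fields, and let $\ff$ be any commutative formal group over $\oo_K$. Then $\CC(N,\ff)$ is a perfect complex of $\Zp[G]$-modules and
\[
R_{N/K}(\ff)=0 .
\]
Moreover, $R_{N/K}(\Gm)=R_{N/K}$.
\end{theorem}

Unless $\ff$ is toric, the hypothesis on the ramification cannot be relaxed.

\begin{theorem}\label{sharp}
If $\ff$ is not toric and $N/K$ is not weakly ramified, then $\CC(N,\ff)$ is not perfect.
\end{theorem}

So for non-toric groups Theorem~\ref{main} covers every extension for which the Euler characteristic exists. For toric groups the complex is always perfect. We do not treat deeper ramification for them, and so we do not prove Conjecture~\ref{conj} in general. Earlier results on the cohomological triviality of one-dimensional formal groups can be found in \cite{EN} and \cite{FM}.

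\begin{remark}
Suppose that $L_\ff(\sigma)$ is a unit of $\Zp[G/I]$. Comparing Theorem~\ref{main} for $\ff$ and for $\Ga^d$ shows that the classes of the finite modules $(\p_N/p\p_N)^d$ and $\ff(\p_N)/\ff(p\p_N)$ differ by the class of $L_\ff(\sigma)e_I+1-e_I$. This difference is zero for tame extensions, but not in general. For example, let $p$ be odd, let $K/\Qp$ be unramified quadratic, let $\ff$ be the Lubin--Tate group of $K$ for the prime element $p$, and let $N/K$ be totally and weakly ramified of degree $p^2$. Then $L_\ff(1)=(1-p)^2$ is not congruent to $1$ modulo $|G|$.
\end{remark}

Taking $\ff=\Gm$ removes the five assumptions of \cite[Th.~1]{BC1}. With \cite[Th.~4.1]{Br} and \cite[Rem.~4.2]{BB} this gives:

\begin{corollary}
Conjecture~\ref{conj} holds for weakly ramified extensions. The global epsilon constant conjecture and the $\Omega(2)$-conjecture hold for weakly ramified Galois extensions of number fields.
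\end{corollary}

The next consequence allows any type of good reduction. Local terms of this kind occur in the refined Birch and Swinnerton-Dyer conjecture of \cite{BM}. The notation is explained in Section~\ref{sec:shape}.

\begin{corollary}\label{corab}
Let $N/K$ be weakly ramified and let $\mathcal A$ be an abelian scheme of dimension $d$ over $\oo_K$ with formal group $\ff$. Assume that $\mathcal A$ has no point of order $p$ over $N$ or over the residue field of $N$. Then the $p$-completion $\ff(\p_N)$ of $\mathcal A(N)$ is a free $\Zp[G]$-module, and
\[
[\ff(\p_N),\rho_N\circ\log_\ff,H_N^d]=d\,(T_{N/K}+U_{N/K})+\partial_I\bigl(q^d\sigma^{-2d}L_\ff(\sigma)\bigr).
\]
\end{corollary}

\medskip
\noindent{\bf Notations.} The residue fields of $K$ and $N$ are $k$ and $\kappa$, and $|k|=q=p^m$. We fix a prime element $\pi$ of $K$, with $\pi=p$ if $K/\Qp$ is unramified. The wild inertia group is $P$, the idempotent of a subgroup $H$ is $e_H$, and $\Lambda=\Zp[G]$. The Artin map sends prime elements to arithmetic Frobenius elements. We abbreviate ``cohomologically trivial'' to c.t. Formal groups are smooth, commutative and of finite dimension. Teichm\"uller representatives are written $[a]$, and $\varphi$ is the Frobenius of $W(\kappa)$. We put $\breve\Z_p=W(\overline{\mathbb F}_p)$, with Frobenius $\phi$. For a $\Zp$-module $X$ we set $\breve X=X\otimes_{\Zp}\breve\Z_p$ and $\Phi=1\otimes\phi^{-1}$.

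\section{The local epsilon constant conjecture for formal groups}\label{sec:def}

\subsection{The shape of Breuning's conjecture}\label{sec:shape}

There is a surjection
\[
\partial\colon Z(\Qpc[G])^\times=\prod_\chi(\Qpc)^\times\longrightarrow K_0(\Lambda,\Qpc),
\]
where $\chi$ runs through the irreducible characters. Its kernel $\Nrd(\Lambda^\times)$ is open in $Z(\Qp[G])^\times$, and $K_0(\Lambda,\Qp)$ is the image of $Z(\Qp[G])^\times$. For $x\in\Qp[G/I]^\times$ we put $\partial_I(x)=\partial(xe_I+1-e_I)$. If $a$ is an endomorphism of a $\Lambda$-module $X$, then $\Nrd(a\mid X)$ has as $\chi$-component the determinant of $a$ on $\Hom_G(V_\chi,X\otimes\Qpc)$.

A perfect complex $C$ with finite cohomology has a class $\cl(C)\in K_0(\Lambda,\Qp)$, which is additive in triangles. We place modules in degree $0$ and normalize by $\cl(\mathrm{coker}\,a)=\partial\Nrd(a)$ for injective $a\colon\Lambda^n\to\Lambda^n$. A bounded complex of c.t.\ $\Lambda$-modules with finitely generated cohomology is perfect.

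We use the following facts from \cite[Sec.~2 and 3]{Br}; see also \cite[Sec.~2]{BC1}.

\begin{itemize}
\item[(B1)] $T_{N/K}$ is represented by the Galois Gau\ss\ sums $\tau_{\Qp}(\Ind_K^{\Qp}\chi)$. Let $H_N$ be the free $\Zp$-module on the embeddings of $N$ into $\Qpc$, and let $\rho_N\colon N\otimes\Qpc\to H_N\otimes\Qpc$ be the natural isomorphism. For a full lattice $\LL=\oo_K[G]\theta$ the element $[\LL,\rho_N,H_N]$ is represented by $\delta_K^{\chi(1)}\NN_{K/\Qp}(\theta\mid\chi)$. Here $\delta_K^2$ is the discriminant of $K$ and $\NN_{K/\Qp}(\theta\mid\chi)$ is the norm resolvent.
\item[(B2)] $T_{N/K}+U_{N/K}-[\LL,\rho_N,H_N]$ lies in $K_0(\Lambda,\Qp)$. Let $\Opt$ be the ring of integers of the maximal tame extension $\Qp^t$. The map $\iota\colon K_0(\Lambda,\Qpc)\to K_0(\Opt[G],\Qpc)$ kills $U_{N/K}$, and by Taylor's fixed point theorem it is injective on $K_0(\Lambda,\Qp)$.
\item[(B3)] For small $\LL$ one has $C_{N/K}=E(\exp\LL)_p-[\LL,\rho_N,H_N]$. Here $E(\exp\LL)_p$ is the refined Euler characteristic of a perfect complex whose cohomology is $(N^\times/\exp\LL)\otimes\Zp$ in degree $0$ and $\Zp$ in degree $1$, and whose extension class is the fundamental class.
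\item[(B4)] $M_{N/K}$ has a representative with component $1$ at ramified $\chi$ and $(1-q^{-1}\chi(\sigma))/(1-\chi(\sigma)^{-1})$ at unramified $\chi\ne1$.
\item[(B5)] $R_{N/K}$, $T_{N/K}$ and $[\LL,\rho_N,H_N]$ are compatible with restriction to subgroups and with passage to quotients. If $N/K$ is tame, then $R_{N/K}=0$.
\end{itemize}

\subsection{Definition of $\CC(N,\ff)$}

In this subsection $N/K$ is arbitrary. Our reference for Cartier theory is \cite{Zi}. Let $\MM$ be the module of $p$-typical curves of the special fibre of $\ff$. It is a $W(k)$-module with operators $\sF$ and $\sV$, where $(\sV\gamma)(X)=\gamma(X^p)$ and $\sF\sV=\sV\sF=p$. The Euler factor of the introduction is
\[
L_\ff(T)=\det\nolimits_{W(k)[1/p]}\bigl(1-T\sF^m\mid\MM[1/p]\bigr)\in\Zp[T].
\]
The operator $\sF$ is bijective on a direct summand of $\MM$ and topologically nilpotent on a complement. The first summand belongs to the maximal toric subgroup of the special fibre. By the rigidity of groups of multiplicative type \cite[Exp.~IX]{SGA3} this subgroup lifts uniquely to a toric subgroup $\TT\subseteq\ff$. Put $\ff'=\ff/\TT$. Then $L_\ff=L_\TT L_{\ff'}$ and $L_{\ff'}\equiv1\pmod p$.

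The ring $\breve N$ is a product of complete fields $L$ with residue field $\overline{\mathbb F}_p$, which are permuted freely by $G/I$. Put $Y_L=\Hom_{\oo_L}(\Gm,\TT)$ and $Y=\bigoplus_LY_L$. Then
\[
\TT(\breve\p_N)=\bigoplus_LY_L\otimes U_L^{(1)}\ \subseteq\ \TT^+:=\bigoplus_LY_L\otimes\widehat{L^\times},
\]
where the hat denotes $p$-completion. Let $\ff^+$ be the pushout of $\TT^+$ along $\TT(\breve\p_N)\to\ff(\breve\p_N)$. It carries commuting actions of $G$ and $\Phi$, and the valuations give an exact sequence
\[
0\to\ff(\breve\p_N)\to\ff^+\to Y\to0 .
\]
For a module or complex $Z$ with an endomorphism $\Phi$, and for $s\in\Zp^\times$, put $\CC_s(Z)=\mathrm{Cone}(1-s\Phi)[-1]$. We define
\[
\CC(N,\ff)=\CC_1(\ff^+).
\]
For $\Gm$ this is the $p$-completion of Serre's representative of the fundamental class, up to sign (see \cite[Prop.~6.1]{Ch} and \cite[Lemma~4.1.1]{BC1}; Shapiro's lemma allows us to use the Frobenius of $\Qp$ in place of that of $K$). For toric groups such complexes are used in \cite{BC2,BC3}.

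We record three standard facts. First, $1-s\Phi$ is surjective on $\breve\Z_p$ and its kernel is generated by a unit. So $\CC_s(\breve X)\simeq X$ for finitely generated $X$. Secondly, if $Z$ is perfect, then for all but finitely many $s$
\begin{equation}\label{perfect}
\cl\CC_s(Z)=-\sum_i(-1)^i\,\partial\Nrd(1-s\Phi\mid H^i(Z)).
\end{equation}
Thirdly, let $\Psi$ be an endomorphism of a finitely generated $\Lambda$-module $X$, and let $X^{\rm bij}$ be the largest summand on which it is bijective. By Lang's theorem $1-\Psi\otimes\phi$ is surjective on $\breve X$, and its kernel is a $\Zp$-form of $\breve X^{\rm bij}$. On this kernel $\Phi$ acts as $\Psi\otimes1$, so
\begin{equation}\label{lang}
\Nrd\bigl(1-t\Phi\mid\ker(1-\Psi\otimes\phi)\bigr)=\Nrd(1-t\Psi\mid X^{\rm bij}).
\end{equation}

\begin{lemma}\label{basic}
a) In $\Qp[G/I][t]$ one has
\[
\Nrd\bigl(1-t(\varphi\otimes\sF)\mid W(\kappa)\otimes_{W(k)}\MM\bigr)=L_\ff(t^m\sigma),\quad
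\Nrd(1-t\Phi\mid Y)=L_\TT(t^m\sigma).
\]

b) The module $\TT^+$ is c.t., and its invariants under a subgroup $H$ form the corresponding module for $N^H$.

c) $\CC(N,\ff)$ is perfect if and only if $\ff'(\p_N)$ is c.t.
\end{lemma}

\begin{proof}
a) Extend scalars to $\Qpc$. The eigenspace of a character $\eta$ of $G/I$ is a sum of $m$ copies of $\MM\otimes_{W(k)}\Qpc$, one for each embedding of $W(k)$. The operator $\varphi\otimes\sF$ permutes them cyclically, and its $m$-th power is $\eta(\sigma)\sF^m$. This gives the first formula. The second follows from (\ref{lang}), since $Y$ is the group of curves of $\TT$ over $\breve\kappa$ fixed by $\sF$.

b) The Galois cohomology of $L^\times$ is trivial because the residue field is algebraically closed \cite[X, \S7]{Se}. This persists after $p$-completion, and $I$ acts trivially on $Y_L$. The assertion on invariants follows from Hilbert's Theorem 90.

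c) By b) the complex $\CC(N,\TT)$ is perfect. The quotient $\CC(N,\ff)/\CC(N,\TT)$ is $\CC_1(\ff'(\breve\p_N))\simeq\ff'(\p_N)$.
\end{proof}

\subsection{Definition of $R_{N/K}(\ff)$}\label{sec:R}

Now let $N/K$ be weakly ramified. Then $\p_N$ is a free $\oo_K[G]$-module \cite[Th.~1.1]{Ko}. Put $\LL=p\p_N$. The logarithm identifies $\ff(\breve\LL)$ with $\breve\LL^d$. Let $J=\ff^+/\ff(\breve\LL)$. For the moment we assume that $\CC(N,\ff)$, or equivalently $\CC_1(J)$, is perfect. Call $s\in\Zp^\times$ \emph{regular} if $L_\ff(s^m\sigma)\in\Qp[G/I]^\times$. This excludes only finitely many $s$.

\begin{lemma}\label{pencil}
For all regular $s$ close enough to $1$, the complex $\CC_s(J)$ is perfect with finite cohomology, and $\cl\CC_s(J)+\partial_I(L_\ff(s^m\sigma))$ does not depend on $s$.
\end{lemma}

\begin{proof}
The kernel of $J\to Y$ is killed by a power of $p$, and $1-\Phi$ is surjective on it with finite kernel. Multiplication by $|G|$ on the lattice $Y$ factors through a free module. For large $c$ we can therefore write $p^c\Phi=\beta\alpha$ with $\Lambda$-linear maps $\alpha\colon J\to\Lambda^n$ and $\beta\colon\Lambda^n\to J$. Enlarging $n$, we may assume that $\beta$ maps onto $Y$. Then $(x,y)\mapsto(1-\Phi)x-\beta y$ maps $J\oplus\Lambda^n$ onto $J$, with finitely generated kernel $\KK$.

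Write $s=1+p^ct$. The automorphism $(x,y)\mapsto(x,y-t\alpha x)$ shows that
\[
\CC_s(J)\simeq[\KK\xrightarrow{\ a_t\ }\Lambda^n],\qquad a_t(x,y)=y-t\alpha x .
\]
Taking $t=0$ we see that $\KK$ is c.t. Choose a submodule $\KK_0\cong\Lambda^n$ of finite index in $\KK$, and view $a_t$ as a matrix that is linear in $t$. For regular $s$ we get
\begin{equation}\label{eqpencil}
\cl\CC_s(J)=\cl(\KK/\KK_0)-\partial\Nrd(a_t).
\end{equation}
The quasi-isomorphism also holds over the polynomial ring $\Qpc[t]$, where $J$ may be replaced by $Y$. Hence each component of $\Nrd(a_t)$ is a non-zero constant multiple of the corresponding component of $\Nrd(1-s\Phi\mid Y)$. Now use Lemma~\ref{basic}~a) and note that $\partial_I(L_{\ff'}(s^m\sigma))$ is locally constant in $s$.
\end{proof}

We take $s=1$ if this is regular, and any regular $s$ close to $1$ otherwise. We define
\[
C_{N/K}(\ff)=\cl\CC_s(J)-d\,[\LL,\rho_N,H_N],\qquad
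M_{N/K}(\ff)=\partial_I\bigl(q^{-d}\sigma^{2d}L_\ff(s^m\sigma)^{-1}\bigr).
\]
By the lemma and (B2), $R_{N/K}(\ff)$ is a well defined element of $K_0(\Lambda,\Qp)$. Clearly $R_{N/K}(\ff)=R_{N/K}(\TT)+R_{N/K}(\ff')$. We will use the decomposition $R_{N/K}(\ff)=D_{N/K}(\ff)+d\,R_{N/K}(\Ga)$, where
\begin{align}
D_{N/K}(\ff)&=\cl\CC_s(J)-d\cl(\p_N/\LL)+\partial_I(L_\ff(s^m\sigma)),\label{D}\\
R_{N/K}(\Ga)&=T_{N/K}+U_{N/K}-[\p_N,\rho_N,H_N]-\partial_I(q^{-1}\sigma^2).\label{Ra}
\end{align}

\begin{lemma}\label{funct}
The perfectness of $\CC(N,\ff)$ passes to subgroups and quotients of $G$, and $R_{N/K}(\ff)$ and $D_{N/K}(\ff)$ are compatible with both operations.
\end{lemma}

\begin{proof}
By (B2) and (B5) only $\CC_s(J)$ and $M_{N/K}(\ff)$ need attention. The complex does not depend on the base field. For quotients we may assume that $\ff=\TT$ or $\ff=\ff'$. In the first case use Lemma~\ref{basic}~b). In the second case the complex is the c.t.\ module $\ff(\p_N)/\ff(p\p_N)$, whose $H$-invariants form the corresponding module for $N^H$.

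The term $M_{N/K}(\ff)$ is visibly compatible with quotients. Let $H$ be a subgroup with Frobenius element $\sigma'$, and let $f$ be the inertia degree of $N^H/K$. For a representation $V$ of $H$ one has
\[
\det\bigl(1-t\sigma\mid(\Ind V)^I\bigr)=\det\bigl(1-t^f\sigma'\mid V^{I\cap H}\bigr).
\]
This deals with $L_\ff$. Comparing degrees and leading coefficients deals with $q^{-1}\sigma^2$.
\end{proof}

\subsection{Plan of the paper}

Section~\ref{sec:setting} reduces the problem to an explicit tower of fields. In Section~\ref{sec:coh} we show that (\ref{D}) vanishes, by resolving the points of $\ff$ in terms of its Cartier module. In Section~\ref{sec:add} we show that (\ref{Ra}) vanishes. Section~\ref{sec:proof} completes the proofs.

\section{The setting}\label{sec:setting}

\subsection{Reductions and notation}

\begin{lemma}\label{brauer}
Let $N/K$ be weakly ramified and let $x\in K_0(\Lambda,\Qp)$. Suppose that $x$ restricts to zero on every subgroup $H$ such that $H\cap P=1$ or $H\cap I\subseteq P$. Then $x=0$.
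\end{lemma}

\begin{proof}
The group $I/P$ acts freely on $P\setminus\{1\}$ \cite[IV, \S2, Prop.~9]{Se}. So the hypothesis applies to all nilpotent subgroups. Since $\Qp^t$ contains $\zeta_p$ and all roots of unity of order prime to $p$, every $\Qp^t$-elementary group is nilpotent. The Witt--Berman induction theorem therefore gives $1=\sum_H\Ind_H^G\rho_H$, with $H$ nilpotent and $\rho_H$ a virtual representation over $\Qp^t$.

Let $f$ represent $x$, viewed as a homomorphism on virtual characters. By hypothesis there are $u_H\in\Zp[H]^\times$ with $f(\Ind_H^G\psi)=\det\psi(u_H)$ for all $\psi$. Then $f(\chi)=\prod_H\det(\rho_H\otimes\chi)(u_H)$. Choosing stable lattices in the constituents of $\rho_H$, we see that $f$ is the reduced norm of an invertible matrix over $\Opt[G]$. Thus $\iota(x)=0$.
\end{proof}

Let $r\ge3$ be a multiple of $m$ and put $Q=p^r$. Let $K_r/K$ be the unramified extension with residue field $\kappa=\mathbb F_Q$. We set
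\[
N_r=K_r(z),\qquad z^Q+\pi z^{Q-1}-\pi=0 .
\]
Then $z$ is a prime element, its trace to $K_r$ is $-\pi$, and $x=1/z$ satisfies $x^Q-x=1/\pi$. Let $\Log(X)=\sum_{0<i<p}(-1)^{i-1}X^i/i$ be the truncation of $\log(1+X)$.

\begin{lemma}\label{tower}
a) $N_r/K$ is Galois and weakly ramified with group $P\rtimes\langle\sigma\rangle$. Here $\sigma z=z$, and $P=\{g_v:v\in\kappa\}\cong\kappa$ with $\sigma g_v\sigma^{-1}=g_{v^q}$. One has $g_vz=z/(1+y_vz)$, where in $\oo_{N_r}/\pi=\kappa[z]/(z^Q)$
\[
y_v=\begin{cases}v&\text{if $K/\Qp$ is ramified,}\\ v+\Log\bigl((vz)^{Q/p}\bigr)&\text{if $K/\Qp$ is unramified.}\end{cases}
\]

b) Every weakly ramified Galois extension of $K$ whose inertia group is a $p$-group lies in $N_r$ for all sufficiently divisible $r$.
\end{lemma}

\begin{proof}
a) The element $x+y$ is a conjugate of $x$ if and only if
\[
y-y^Q=\frac{p/\pi}{1-z^{Q-1}}\sum_{0<i<Q}\frac1p\binom Qi(yz)^i .
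\]
By Hensel's lemma there is exactly one solution $y_v$ in each residue class $v$. This gives the Galois group, and $g_vz-z$ has valuation $2$ for $v\ne0$. Modulo $\pi$ we have $y_v^Q=v$, and the right hand side is $(p/\pi)\Log((y_vz)^{Q/p})$. In particular $y_v\equiv v$ modulo $z^{Q/p}$. Since $(Q/p)^2\ge Q$, we may replace $y_v$ by $v$ inside $\Log$.

b) Let $N/K$ be such an extension. For sufficiently divisible $r$ the extension $NK_r/K_r$ is totally ramified and elementary abelian, with conductor dividing $\pi^2$. After multiplying $r$ by $p$, the element $-\pi$ is a norm. The norm group then contains $(-\pi)^\Z\mu_{Q-1}U_{K_r}^{(2)}$, which is the norm group of $N_r/K_r$.
\end{proof}

For $N=N_r$ we put $A=\p_N/\pi\p_N$. We write $A_0$ for the algebra $z\kappa[z]/(z^{Q+1})$ with the semilinear $G$-action given by $\sigma z=z$ and $g_vz=z/(1+vz)$. Thus $A=A_0$ if $K/\Qp$ is ramified. In both algebras $\sum_vg_vz=-z^Q\ne0$, so $z$ is a free generator over $\kappa[P]$.

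Let $\RR=W(\kappa)[P]$. We let $P$ act by multiplication and $\sigma$ by $ag_v\mapsto\varphi^m(a)g_{v^q}$. Then $\RR$ is a free $W(k)[G]$-module of rank one, and $A\cong A_0\cong\RR/p$ as $\Lambda$-modules. We extend $\varphi$ to $\RR$ by letting it act on coefficients only. As in \cite{Ra}, consider the elements
\[
\xi_i=\sum_{v\ne0}[v]^{-i}g_v .
\]
Both $\varphi$ and multiplication by $\xi_i$ commute with $G$, and $\varphi(\xi_1)=\xi_p$. For $0<i<Q-1$ the element $\xi_i$ kills $e_P$. It is invertible on $(1-e_P)\RR[1/p]$, because Gau\ss\ sums do not vanish.

\subsection{A relation between Witt vectors}

Let $\hat W(A_0)$ be the group of Witt vectors with entries in $A_0$, almost all zero. It is an $\RR$-module with operators $F$ and $V$.

\begin{lemma}\label{relation}
There are $\lambda\in\Zp^\times\xi_{p-1}$ and $u\in1+p^{r-2}\Zp$ such that
\[
F[z]=\lambda[z]\ \text{ in }\hat W(A_0),\qquad\lambda\xi_1=pu\,\xi_p\ \text{ in }\RR .
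\]
\end{lemma}

\begin{proof}
In $W(\Fp[[X]])$ there is a unique expansion
\[
[1+X]^{-a}=\sum_{n,j\ge0}V^n\bigl(c^{(a)}_{n,j}[X]^j\bigr),\qquad c^{(a)}_{n,j}\in\Zp,
\]
in which $p\nmid j$ whenever $n>0$. Apply $F^n$ and use $[1+X]^{p^n}\equiv(1+[X])^{p^n}$ modulo $V^{n+1}$. This gives $c^{(a)}_{0,j}\equiv\binom{-ap^n}{jp^n}$ modulo $p^{n+1}$. Hence every $c^{(1)}_{0,j}$ is a unit. Since $\binom{-p^{n+1}}{p^n}=p\binom{-p^n}{p^{n+1}}$ for $n\ge1$, we also get $c^{(p)}_{0,1}=p\,c^{(1)}_{0,p}$.

Substituting $X=vz$ and summing over $v$ yields
\[
\xi_i[z]^a=(Q-1)\sum_{j\equiv ip^n\ (\mathrm{mod}\ Q-1)}V^n\bigl(c^{(a)}_{n,j}[z]^{j+ap^n}\bigr),
\]
and only terms with $j+ap^n\le Q$ survive. Let $a\ge1$ and $1\le i\le p$. For $n=0$ only $j=i$ occurs. For $n>0$ we need $n<r$ and $0<j<Q$. If $ip^n<Q$, this forces $j=ip^n$, which is excluded. So the only other possible term has $i=p$, $n=r-1$ and $j=1$, and it is killed by $p$. Therefore
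\[
\xi_{p-1}[z]=(Q-1)c^{(1)}_{0,p-1}[z]^p,\qquad
\xi_1[z]^p=p\,\xi_p[z]=(Q-1)p\,c^{(1)}_{0,p}[z]^{p+1}.
\]
The first equation defines $\lambda$. Next, $\xi_{p-1}\xi_1$ is $\xi_p$ times a Jacobi sum that is fixed by $\varphi$. So $\lambda\xi_1=w\xi_p$ with $w\in\Zp$, and the second equation gives $(w-p)\xi_p[z]=0$. It also shows that $p^{r-2}\xi_p[z]$ is a unit multiple of $V^{r-2}[z^{(p+1)p^{r-2}}]\ne0$. Hence $w\equiv p\pmod{p^{r-1}}$.
\end{proof}

\section{The computation of the cohomological term}\label{sec:coh}

This section is devoted to the following result.

\begin{prop}\label{cohprop}
Let $N/K$ be tame, or weakly ramified with $I=P$. Then $\CC(N,\ff)$ is perfect and $D_{N/K}(\ff)=0$.
\end{prop}

If $N/K$ is tame, then $Y$ is projective and all the modules $\p_N^j/\p_N^{j+1}$ are c.t. Filtering $J$ gives $\cl\CC_s(J)=d\cl(\p_N/\LL)-\partial_I(L_\TT(s^m\sigma))$. Moreover $\partial_I(L_{\ff'}(s^m\sigma))=0$, because $e_I\in\Lambda$. This proves the tame case.

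For the other case we work with $N=N_r$ and descend by Lemmas~\ref{funct} and~\ref{tower}~b). We may assume that $\ff=\ff'$ or $\ff=\TT$.

\subsection{Passage to $A_0$}

Let $B$ be a finite nilpotent $\kappa$-algebra with semilinear $G$-action, and let $c\colon G\to1+B$ be a cocycle. Let $J(B)$ be the group $\ff(\breve B)\oplus Y$, with $\Phi$ acting diagonally and
\[
g(x,y)=\bigl(gx+(gy)(c_g),\,gy\bigr).
\]
Up to isomorphism it depends only on the cohomology class of $c$. We equip $A$ and $A_0$ with the cocycles that are trivial on $\sigma$ and take the values $(1+y_vz)^{-1}$ and $(1+vz)^{-1}$ at $g_v$.

The splitting $y\mapsto y\otimes z$ identifies $\ff^+/\ff(\pi\breve\p_N)$ with $J(A)$. For $j\ge1$ one has $\ff(\pi^j\breve\p_N)/\ff(\pi^{j+1}\breve\p_N)\cong\breve A^d$. So we may replace $J$ and $\p_N/\LL$ in (\ref{D}) by $J(A)$ and $A$.

\begin{lemma}\label{toA0}
The module $J(A)$ is c.t.\ if and only if $J(A_0)$ is. The complex $\CC_s(J(A))$ is perfect if and only if $\CC_s(J(A_0))$ is, and for regular $s$ the two then have the same class.
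\end{lemma}

\begin{proof}
We may assume that $K/\Qp$ is unramified. Let $S=\oo_N/\pi$ and $w=z^{Q/p}\in S$. Then $w^p=0$ and $g_vw=w/(1+v^{Q/p}w)$. The truncated logarithm is a homomorphism on $1+w\kappa[w]$. Hence the formulae
\[
g_v\ell=\ell-\Log(v^{Q/p}w),\qquad\sigma\ell=\ell
\]
extend the action of $G$ to $S'=S[\ell]/(\ell^p)$. Put $B=A\otimes_SS'$ and $z'=z/(1+z\ell)\in B$. Since $y_v+g_v\ell=v+\ell$, we find
\[
g_vz'=\frac{z'}{1+vz'},\qquad\frac1{1+y_vz}\cdot\frac{1+z\ell}{g_v(1+z\ell)}=\frac1{1+vz'} .
\]
So $z'$ generates a copy of $A_0$ in $B$, and the two cocycles become cohomologous. Thus $J(A)$ and $J(A_0)$ both embed into $J(B)$.

Let $A'$ be $A$ or $A_0$. In both cases $B=A'[\ell]/(\ell^p)$. Let $D$ be the derivative with respect to $\ell$, with $z$, respectively $z'$, held constant. It commutes with $G$, because $w=z^{Q/p}=z'^{Q/p}$. Consider the sequence
\[
0\to\ff(\breve A')\to\ff(\breve B)\xrightarrow{\ b\,\mapsto\,\omega(b)Db\ }\breve B^d\xrightarrow{\ h\,\mapsto\,D^{p-1}h+h^{[p]}\ }\breve A'^{\,d}\to0 ,
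\]
which is modelled on \cite{AM}. Here $\omega(X)\,dX$ is the vector of normalized invariant differentials, and $h^{[p]}$ is the $p$-th power map of the Lie algebra of $\ff$. All maps are homomorphisms and commute with $G$ and $\Phi$. Translation by $b$ conjugates $D$ into $D+h$, where $h=\omega(b)Db$ is viewed as an invariant vector field. So Jacobson's formula gives $0=(D+h)^p=D^{p-1}h+h^{[p]}$, and the sequence is a complex. Filter it by the powers of $z$, respectively $z'$. Each graded piece is obtained by tensoring from the exact sequence
\[
0\to\kappa\to\kappa[\ell]/(\ell^p)\xrightarrow{D}\kappa[\ell]/(\ell^p)\xrightarrow{D^{p-1}}\kappa\to0 .
\]
Hence the sequence is exact.

The module $B$ is an iterated extension of copies of $A'$, so it is c.t. It follows that $J(B)/J(A')$ is c.t.\ and that $\cl\CC_s(J(B)/J(A'))=d(\cl B-\cl A')$. This is the same for both choices of $A'$.
\end{proof}

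Only the special fibre of $\ff$ matters from now on. If it has finite height, put $X=\RR\otimes_{W(k)}\MM$. This is a finitely generated free $\Lambda$-module with endomorphisms $\sF=\varphi\otimes\sF$ and $\sV=\varphi^{-1}\otimes\sV$, and $X/\sV X\cong A_0^d$.

Cartier's theorem provides a $W(k)$-balanced pairing $\hat W(A_0)\times\MM\to\ff(A_0)$ with
\[
[a]*\gamma=\gamma(a),\qquad Fw*\gamma=w*\sV\gamma,\qquad Vw*\gamma=w*\sF\gamma .
\]
Its values generate $\ff(A_0)$. Define a $\Lambda$-linear map
\[
\mathrm{ev}\colon X\to\ff(A_0),\qquad\xi\otimes\gamma\mapsto(\xi[z])*\gamma .
\]
By Lemma~\ref{relation} we have $\mathrm{ev}\circ(\sV-\lambda)=0$.

On $X[1/p]$ write $\sV-\lambda=\sV(1-\Psi)$ with $\Psi=\sF\lambda/p$. By the same lemma $\Psi$ is zero on $e_PX[1/p]$, and on the complement $\Psi=u\,\sF\xi_1^{-1}\xi_p=u\,\xi_p^{-1}\sF\xi_p$. Since $X$ is induced from the $\langle\sigma\rangle$-module $W(\kappa)\otimes\MM$, Lemma~\ref{basic}~a) gives
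\begin{equation}\label{detPsi}
\Nrd(1-t\Psi\mid X)=e_P+(1-e_P)\Nrd\bigl(L_\ff(t^mu^m\sigma)\bigr).
\end{equation}

\subsection{Formal groups without toric part}

\begin{lemma}\label{resolution}
If the special fibre has finite height and no toric part, then the sequence
\[
0\to X\xrightarrow{\ \sV-\lambda\ }X\xrightarrow{\ \mathrm{ev}\ }\ff(A_0)\to0
\]
is exact.
\end{lemma}

\begin{proof}
Since $z$ generates $A_0$, we have $\hat W(A_0)=\RR\cdot[z]+V\hat W(A_0)$. So the subgroups $\Gamma_n$ generated by $\hat W(A_0)*\sF^n\MM$ satisfy $\Gamma_n\subseteq\mathrm{ev}(X)+\Gamma_{n+1}$. Now $\Gamma_0=\ff(A_0)$, and $\Gamma_n=0$ for large $n$ because $\sF$ is topologically nilpotent. Hence $\mathrm{ev}$ is surjective.

The eigenvalues of $\Psi$ have positive valuation, so $\det(1-\Psi)$ is a unit. Thus $\sV-\lambda$ is injective, and its cokernel has order $|X/\sV X|=|A_0|^d=|\ff(A_0)|$.
\end{proof}

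In this situation $L_\ff(u^m\sigma)$ is a unit of $\Lambda$. So $\ff(A_0)$ is c.t., and by (\ref{detPsi})
\begin{equation}\label{nontoric}
\cl\ff(A_0)=d\cl A_0-\partial_I\bigl(L_\ff(u^m\sigma)\bigr).
\end{equation}
Both assertions are trivial for $\Ga$, and they are stable under extensions of formal groups over $k$. The submodules $\ker\sF^j$ of $\MM$ exhibit any formal group over $k$ as an iterated extension of copies of $\Ga$ and a group of finite height. Hence both assertions hold whenever $\ff=\ff'$.

For such $\ff$ we have $\CC_1(J(A_0))\simeq\ff(A_0)$. So $\CC(N_r,\ff)$ is perfect and
\[
D_{N_r/K}(\ff)=\partial_I\bigl(L_\ff(\sigma)/L_\ff(u^m\sigma)\bigr).
\]
The same formula follows for every Galois subextension $N/K$. Fix $N$ and let $r$ grow. Then $u$ tends to $1$ and $\ker\partial$ is open, so $D_{N/K}(\ff)=0$.

\subsection{Toric groups}

Let $\ff=\TT$. By Lemmas~\ref{basic}~b) and~\ref{toA0} the module $J(A_0)$ is c.t. The construction of $\mathrm{ev}$ works equally over $\breve\kappa$, where $\sV$ becomes $\sV\otimes\phi^{-1}$. We obtain a complex of c.t.\ modules with an action of $\Phi$,
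\[
Z=\bigl[\breve X\xrightarrow{\ \sV\otimes\phi^{-1}-\lambda\ }\breve X\xrightarrow{\ \mathrm{ev}\ }J(A_0)\bigr],
\]
placed in degrees $-2,-1,0$.

\begin{lemma}
One has $H^0(Z)=Y$, the group $H^{-1}(Z)$ is finite, and $H^{-2}(Z)$ is finitely generated with $\Nrd(1-s\Phi\mid H^{-2}(Z))=\Nrd(1-s\Psi\mid X)$. In particular $Z$ is perfect.
\end{lemma}

\begin{proof}
Each eigenvalue of $\Psi$ is zero or a unit. Choose a $\Psi$-stable $\Lambda$-submodule $X'$ of finite index in $X$. The assertion on $H^{-2}(Z)$ follows from (\ref{lang}) applied to $X'$.

For the rest we use quasi-algebraic groups over $\overline{\mathbb F}_p$ \cite{Se2}. The map $1-\Psi\otimes\phi$ is surjective on $\breve X'$. So the cokernel of the first differential of $Z$ is isomorphic to the cokernel of
\[
1-\Psi\otimes\phi\colon(X/X')\otimes\breve\Z_p\to(\sV^{-1}X/X')\otimes\breve\Z_p .
\]
This map has finite kernel, as it is a restriction of the Lang isogeny of $(p^{-a}X'/X')\otimes\breve\Z_p$ for large $a$. The dimension of its cokernel is therefore the length of $X/\sV X$. This is also the dimension of the connected group $\ff(\breve A_0)$.

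Let $\gamma_1,\dots,\gamma_d$ lift a basis of $\MM/\sV\MM$. The map $\breve\kappa^{Qd}\to\ff(\breve A_0)$ given by $(a_{v,i})\mapsto\sum\gamma_i(a_{v,i}\,g_vz)$ takes values in $\mathrm{ev}(\breve X)$. Its differential at $0$ is bijective, because the $g_vz$ form a basis of $A_0$. So $\mathrm{ev}(\breve X)=\ff(\breve A_0)$, which gives $H^0(Z)=Y$. Comparing dimensions shows that $H^{-1}(Z)$ is finite.
\end{proof}

Let $Z'=[\breve X\to\breve X]$ in degrees $-1,0$, so that $Z$ is the cone of $Z'\to J(A_0)$. On the kernel of $1-s\Phi$ in $\breve X$ the operator $\sV\otimes\phi^{-1}$ acts as $s^{-1}\sV$. Hence $\CC_s(Z')$ is quasi-isomorphic to $s^{-1}\sV(1-s\Psi)\colon X\to X$. For all but finitely many $s$ we get, using (\ref{perfect}) and Lemma~\ref{basic}~a) in the second line,
\begin{align*}
\cl\CC_s(Z')&=d\cl A_0+\partial\Nrd(1-s\Psi\mid X),\\
\cl\CC_s(Z)&=-\partial\Nrd(1-s\Psi\mid X)-\partial_I(L_\ff(s^m\sigma)).
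\end{align*}
The sum of the two lines is $\cl\CC_s(J(A_0))$. Thus $D_{N_r/K}(\ff)=0$, and Proposition~\ref{cohprop} is proved.\qed

\section{The computation of $T_{N/K}-[\p_N,\rho_N,H_N]$}\label{sec:add}

\begin{prop}\label{addprop}
If $N/K$ is weakly ramified with $I=P$, then $R_{N/K}(\Ga)=0$.
\end{prop}

We may again assume that $N=N_r$. We write $f\sim f'$ if $f/f'\in\Nrd(\Opt[G]^\times)$. By (B2) it suffices to compute up to $\sim$.

\subsection{Norm resolvents and Gau\ss\ sums}

Gau\ss\ sums are inductive in degree zero, so $\tau_{\Qp}(\Ind\chi)=\tau_K(\chi)\tau_{\Qp}(\Ind1)^{\chi(1)}$. The quotient $\tau_{\Qp}(\Ind1)/\delta_K$ lies in $\Qp^t$, by (B2) for the extension $K/K$. It is a unit by the conductor-discriminant formula. These two factors therefore cancel in (\ref{Ra}).

Let $\beta$ generate $W(\kappa)$ over $W(k)[\sigma]$. Then $\theta=z\beta$ generates $\p_N$ over $\oo_K[G]$, and
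\[
\sum_{g\in G}g(\theta)g^{-1}=\Bigl(\sum_i\sigma^i(\beta)\sigma^{-i}\Bigr)\rr,\qquad\rr=\sum_{g\in P}g(z)g^{-1}.
\]
The first factor is a unit of $W(\kappa)[\sigma]$. Put $\NN\rr=\prod_\omega\omega(\rr)$, where $\omega$ runs through automorphisms of $\Qpc$ representing the embeddings of $K$ and acts on coefficients. Then the norm resolvent of $\theta$ is $\sim\Nrd(\NN\rr)$. Another choice of representatives changes $\Nrd(\NN\rr)$ only up to $\sim$.

Let $\mathbf e$ denote the standard additive character of a $p$-adic field, and let $b$ generate $\p_K^{-2}\mathfrak D_K^{-1}$, where $\mathfrak D_K$ is the absolute different. If $\chi$ is unramified, then $\tau_K(\chi)=\chi(b)\chi(\sigma)^2$, and we put $\zeta_\chi=1$.

If $\chi$ is irreducible and ramified, it is induced from a character $\psi$ of conductor $\pi^2$ of the unramified extension $K'/K$ of degree $\chi(1)$, and $\psi$ is trivial on Teichm\"uller units. Define $c\neq0$ in the residue field of $K'$ by $\psi(1+\pi a)=\mathbf e_{K'}(-b[c]\pi a)$, and put $\zeta_\chi=\mathbf e_{K'}(b[c])$. Summing first over $a$, we find
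\[
\tau_{K'}(\psi)=\sum_{x\ne0}\sum_a\psi\bigl(b(1+\pi a)\bigr)\,\mathbf e_{K'}\bigl(b[x](1+\pi a)\bigr)=\psi(b)\,q^{\chi(1)}\zeta_\chi .
\]
The character $\eta=\det\Ind_{K'}^K1$ is unramified and $\eta^2=1$. So $\tau_K(\Ind_{K'}^K1)=\eta(b)$, while $\det_\chi(b)=\eta(b)\psi(b)$. Hence $\tau_K(\chi)=\det_\chi(b)\,q^{\chi(1)}\zeta_\chi$.

The function $\chi\mapsto\det_\chi(b)$ is the reduced norm of an element of $G$. In view of (\ref{Ra}), Proposition~\ref{addprop} is thus reduced to
\begin{equation}\label{goal}
\Nrd(\NN\rr)\sim\bigl(q^{\chi(1)}\zeta_\chi\bigr)_\chi .
\end{equation}

Let $\Delta\colon\Qpc[P]\to\Qpc[P\times P]$ be the diagonal map. For $y=\sum y_gg\in\Qpc[P]^\times$ put $j(y)=(y\otimes y)/\Delta(y)$. Then $j$ is multiplicative, $j(y)=1$ if and only if $y\in P$, and
\begin{equation}\label{structure}
y_gy_{g'}=\sum_{h\in P}j(y)_{(gh^{-1},\,g'h^{-1})}\,y_h .
\end{equation}
In particular, $y$ has integral coefficients if $j(y)$ has.

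\subsection{Ramified base fields}

Assume that $K/\Qp$ is ramified, and let $K_0$ be its maximal unramified subfield. The traces of $\p_K^{-1}\mathfrak D_K^{-1}$ and of $\p_K^{-2}\mathfrak D_K^{-1}$ to $K_0$ are both $p^{-1}\oo_{K_0}$. So we can choose $b$ with $\Tr_{K/K_0}b=0$. Then $\zeta_\chi=1$ for all $\chi$.

Write $\oo=\oo_{K_r}$. We have $g(\rr)=\rr g$ for $g\in P$, so $j(\rr)$ has coefficients in $K_r$. By (\ref{structure}) they are the structure constants of $\p_N$ in the basis $g(z)$, and hence lie in $\oo$. The coefficients of $\rr^{-1}$ form the dual basis for the trace form. They span $\p_N^{1-2Q}=\pi^{-2}\p_N$. The same argument applied to $\pi^2\rr^{-1}$ therefore shows that $\pi^2j(\rr)^{-1}$ is integral.

It follows that the c.t.\ module $\oo[P\times P]/(j(\rr))$, a variant of the torsion module of Chase \cite{Cha}, is killed by $\pi^2$ and hence by $p$. So it is free over $\kappa[P\times P]$. Its rank is one, because $j(\rr)$ has augmentation $-\pi$. Comparing Fitting ideals, the norm of $j(\rr)$ to $W(\kappa)[P\times P]$ is $p$ times a unit.

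Choose the representatives $\omega$ as products $\omega_1\omega_2$, where $\omega_2$ fixes $W(\kappa)$ and runs through the $K_0$-embeddings of $K$, and $\omega_1$ runs through the embeddings of $K_0$. Then $y=\NN\rr/q$ satisfies $j(y)\in W(\kappa)[P\times P]^\times$. So $y$ and $y^{-1}$ are integral. If $\omega$ lies in the inertia group of $\Qp$, then $j(\omega y/y)=1$. Thus $\omega y/y$ is an element of $P$ that reduces to $1$ in $\overline{\mathbb F}_p[P]$, and so it is $1$. Hence $y\in\Opt[P]^\times$, which proves (\ref{goal}).

\subsection{Unramified base fields}

Now assume that $K/\Qp$ is unramified. By restriction we may take $K=\Qp$, and we choose $b=p^{-2}$. Put $\zeta_{p^2}=\mathbf e(p^{-2})$, $\zeta_p=\zeta_{p^2}^p$ and $L=K_r(\zeta_p)$. By class field theory the characters of $P$ are the $\psi_c$, $c\in\kappa$, given by $\psi_c(1+pa)=\zeta_p^{-\Tr(ca)}$. For ramified $\chi$, with $c$ as above, $\chi|_P$ is the sum of the $\psi_{c'}$ over the conjugates $c'$ of $c$, and $\zeta_\chi=\zeta_{p^2}^{\sum[c']}$.

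We construct a resolvent from $p$-th roots of Artin--Hasse exponentials. This follows the use of Dwork's exponential in \cite{PV}. By Dwork's lemma, for an element $a$ of a torsion-free $\Zp$-algebra with a Frobenius lift $F$, the series
\[
\EE(a,T)=\exp\Bigl(\sum_{n\ge0}F^n(a)\,T^{p^n}/p^n\Bigr)
\]
has coefficients in that algebra. Let $\varpi$ be the prime element of $\Qp(\zeta_p)$ with $\EE(1,\varpi)=\zeta_p$. Then $\EE(a):=\EE(a,\varpi)$ is a $\Zp$-linear map $W(\kappa)\to U_L^{(1)}$. If $\omega\in\Gal(L/K_r)$ sends $\zeta_p$ to $\zeta_p^n$, then $\omega\varpi=[n]\varpi$, and so
\begin{equation}\label{eigen}
\omega\,\EE(a)=\EE([n]a).
\end{equation}
Extend $\EE$ to a homomorphism $p^{-1}W(\kappa)\to(\Qpc)^\times$ such that $\EE(a/p)=\zeta_{p^2}^a$ for $a\in\Zp$. Define $E\in\Qpc[P]^\times$ by $\psi_c(E)=\EE([c]/p)$. Then $\Nrd(E)=(\zeta_\chi)_\chi$. So (\ref{goal}) will follow once we show that $pE/\rr\in\Opt[P]^\times$.

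\begin{lemma}\label{integral}
The element $j(pE)$ lies in $W(\kappa)[P\times P]$.
\end{lemma}

\begin{proof}
Its value at $(\psi_c,\psi_{c'})$ is $p\,\EE\bigl(([c]+[c']-[c+c'])/p\bigr)$. By (\ref{eigen}) its coefficients lie in $K_r$. It remains to show that they are integral.

Let $h_a\in P$ be the Artin symbol of $1-p[a]$. Then $\psi_c\bigl(\sum_{a\ne0}[a]^{-p^l}h_a\bigr)$ is $[c]^{p^l}$ times the Gau\ss\ sum $\sum_{a\ne0}[a]^{-1}\zeta_p^{\Tr a}$, which is a prime element of $L$. So for every $l\in\Z$ the function $c\mapsto\varpi[c]^{p^l}$ comes from $\oo_L[P]$.

Say that an element of $W(\Fp[X,X'])$ has weight $i$ if its $n$-th coordinate is a form of degree $ip^n$ for all $n$. We have $[X]+[X']-[X+X']=V\gamma$ with $\gamma$ of weight $p$. Write $\EE(\gamma,T)=\sum_i\gamma_iT^i$. Then $\gamma_i$ has weight $pi$, so $V\gamma_i$ has weight $i$. Since $V=p\varphi^{-1}$ on $W(\kappa)$, the value above equals $\sum_i\varpi^i(V\gamma_i)(c,c')$.

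An element of weight $i$ is a convergent integral combination of vectors $V^n[X^aX'^{a'}]$ with $a+a'=ip^n$. Hence our function is a convergent integral combination of the functions
\[
\varpi^ip^n[c]^{a/p^n}[c']^{a'/p^n},\qquad a+a'=ip^n .
\]
The $p$-adic digits of $a$ and $a'$ add up to at most $i+n(p-1)$. This is clear if $p^n\mid a$. Otherwise the digits in positions below $n$ contribute at most $1+n(p-1)$, and the others at most $i-1$. Since $i+n(p-1)$ is the valuation of $\varpi^ip^n$ in $L$, each of these functions is an $\oo_L$-multiple of a monomial in the $\varpi[c]^{p^l}$ and $\varpi[c']^{p^l}$.
\end{proof}

\begin{lemma}\label{galois}
If $\omega$ lies in the inertia group of $\Qp$, then $\omega(E)=E\cdot\omega|_N$.
\end{lemma}

\begin{proof}
By Lemma~\ref{integral} the map $\omega\mapsto\omega(E)/E$ is a homomorphism $\Gal(\Qpc/K_r)\to P$. On $\Gal(\Qpc/L)$ its composite with $\psi_c$ is the Kummer character of $\EE([c])$. Every principal unit of $K_r$ is of the form $\NN_{L/K_r}(1+pa)=(1+pa)^{p-1}$ with $a\in W(\kappa)$. So we must show that the Hilbert symbol of $L$ satisfies
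\[
(\EE([c]),1+pa)=\zeta_p^{-(p-1)\Tr(ca)} .
\]
For $c=0$ this is trivial. For $c=1$ it holds because a unit $v\in\Zp^\times$ acts on $\zeta_{p^2}$ by the exponent $v^{-1}$.

Let $x$ be a prime element of $L$ and let $y\in p\oo_L$. Then $1-xy\in U_L^{(p)}$ is orthogonal to all units. Expanding the Steinberg relation
\[
\Bigl(\frac{1-x}{1-xy},\frac{x(1-y)}{1-xy}\Bigr)=1
\]
gives $(1-x,1-y)=(1-xy,\varpi)$. This depends only on $xy$ modulo $\varpi^{p+1}$. Since $\EE([c])\equiv1+[c]\varpi$ modulo $\varpi^2$, we get $(\EE([c]),1+pa)=(\EE(1),1+pa[c])$ for $c\ne0$. So the case $c=1$ suffices.
\end{proof}

Let $\oo^{\rm nr}$ be the ring of integers of $\Qp^{\rm nr}$. By Lemma~\ref{galois} we have $pE=\sum_{g\in P}g(z')g^{-1}$ for a normal basis generator $z'$ of $N\Qp^{\rm nr}/\Qp^{\rm nr}$ of trace $p$. By Lemma~\ref{integral} and (\ref{structure}), the lattice $\oo^{\rm nr}[P]z'$ is closed under multiplication. So $z'$ is integral, and its norm lies in $(\oo^{\rm nr}[P]z')^P=p\oo^{\rm nr}$. Hence $z'$ lies in the maximal ideal, and $z'=hz$ with $h\in\oo^{\rm nr}[P]$. Taking traces shows that $h$ has augmentation $-1$, so $h$ is a unit. Since $pE=h\rr$, this proves (\ref{goal}) and Proposition~\ref{addprop}.\qed

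\section{Proofs of Theorems \ref{main} and \ref{sharp}}\label{sec:proof}

Let $N/K$ be weakly ramified. Perfectness can be checked on a Sylow $p$-subgroup, so $\CC(N,\ff)$ is perfect by Proposition~\ref{cohprop}. The same proposition and Lemmas~\ref{funct} and~\ref{brauer} give $D_{N/K}(\ff)=0$. Hence
\begin{equation}\label{allequal}
R_{N/K}(\ff)=d\,R_{N/K}(\Ga).
\end{equation}

\begin{lemma}\label{compare}
One has $R_{N/K}(\Gm)=R_{N/K}$.
\end{lemma}

\begin{proof}
We first show that $\partial_I(1-q\sigma)=0$. This element is compatible with subgroups and quotients, as in Lemma~\ref{funct}, and it vanishes for tame extensions. By Lemmas~\ref{brauer} and~\ref{tower} we may assume that $N=N_r$. Apply (\ref{detPsi}) to $\Gm$ with $t=p/u$. Then $t\Psi=u^{-1}\sF\lambda$ is a topologically nilpotent endomorphism of $X$, so $1-t\Psi$ is an automorphism of $X$. As $1-q\sigma\in\Lambda^\times$, the claim follows. The anti-involution $g\mapsto g^{-1}$ of $\Lambda$ then gives $\partial_I(1-q\sigma^{-1})=0$.

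Put $x_N=R_{N/K}-R_{N/K}(\Gm)$. For unramified $\chi\ne1$ we have
\[
\frac{1-q^{-1}\chi(\sigma)}{1-\chi(\sigma)^{-1}}=\frac{q^{-1}\chi(\sigma)^2}{1-\chi(\sigma)}\,\bigl(1-q\chi(\sigma)^{-1}\bigr).
\]
The complex in (B3) is isomorphic to $\CC_1(J)$, and its $\chi$-component is acyclic for $\chi\ne1$. So away from the trivial character $E(\exp\LL)_p$ is given by (\ref{eqpencil}) with $t=0$. Taking $s$ close to $1$ and using (B4) and the openness of $\ker\partial$, we obtain
\[
x_N=\partial(c_Ne_G+1-e_G)\quad\text{for some }c_N\in\Qp^\times .
\]

Let $K'/K$ be unramified of degree $p^n$, where $p^n\in p|G|\Zp$, and put $c=c_{NK'}$. By (B5), (\ref{allequal}) and Proposition~\ref{addprop} we have $x_{K'}=0$. Since $x_{NK'}$ maps to $x_{K'}$, this forces $c\equiv1\pmod{p^n}$. Since it also maps to $x_N$, we get $x_N=\partial(1+(c-1)e_G)$. This is zero because $(c-1)e_G\in p\Lambda$.
\end{proof}

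\begin{proof}[Proof of Theorem~\ref{main}]
If $N/K$ is tame, then $R_{N/K}(\Ga)=R_{N/K}(\Gm)=R_{N/K}=0$ by (\ref{allequal}), Lemma~\ref{compare} and (B5). If $I=P$, then $R_{N/K}(\Ga)=0$ by Proposition~\ref{addprop}. Lemmas~\ref{funct} and~\ref{brauer} now give $R_{N/K}(\Ga)=0$ for every weakly ramified extension. The theorem follows from (\ref{allequal}) and Lemma~\ref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We argue with the formal norm, as in \cite{Ha}. Choose a subgroup $H\subseteq G_2$ of order $p$ and put $K'=N^H$. By Lemma~\ref{basic}~c) it suffices to show that the norm $\ff'(\p_N)\to\ff'(\p_{K'})$ is not surjective. Since the ramification break of $N/K'$ is at least $2$, we have $\Tr_{N/K'}(\p_N)\subseteq\p_{K'}^2$ by \cite[V, \S3, Lemma~4]{Se}.

The power series giving the sum of $p$ points of $\ff'$ is invariant under cyclic permutation of the points. Evaluate it at the conjugates of a point $x=(x_i)$. The free orbits of monomials contribute traces, and the fixed monomials contribute norms of monomials in the $x_i$. So the formal norm of $x$ is congruent to $h\cdot(\NN_{N/K'}x_i)_i$ modulo $\p_{K'}^2$, for a fixed matrix $h$ over $\oo_K$. Taking the $p$ points equal shows that the reduction of $h$ is the tangent map of the Verschiebung of the special fibre of $\ff'$. It is not invertible, because $\ff'$ is non-zero and has no toric part. So the norm is not surjective.
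\end{proof}

\begin{proof}[Proof of Corollary~\ref{corab}]
The polynomial $L_\ff$ divides the reversed characteristic polynomial of Frobenius of $\mathcal A_k$ in $\Zp[T]$. Since $p\nmid|\mathcal A(\kappa)|$, the element $L_\ff(\sigma)$ is a unit of $\Zp[G/I]$. By Lemma~\ref{basic}~a) the map $1-\Phi$ is then bijective on $Y$. So $\CC(N,\ff)\simeq\ff(\p_N)$. This module is c.t.\ by Theorem~\ref{main} and torsion-free by assumption, hence projective. It is free because it is rationally free. The left hand side of the asserted formula is $-C_{N/K}(\ff)$, so the formula is the equation $R_{N/K}(\ff)=0$.
\end{proof}

\end{document}
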